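# Totally symmetric polymorphisms make ω-categorical constraint satisfaction tractable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodirsky, Macpherson and Thapper conjectured in 2011 that every ω-categorical structure with totally symmetric polymorphisms of all arities has a polynomial-time constraint satisfaction problem. We prove the conjecture by showing that these are exactly the ω-categorical problems definable in the two-way modal μ-calculus on incidence graphs. We also show that, up to homomorphic equivalence, the templates are the structures that are interpretable in (ℚ,<) and have a semilattice polymorphism. The same argument gives a two-way Janin–Walukiewicz theorem on finite structures for properties preserved under adding edges.

## 1. Introduction

All structures have a nonempty domain and a finite relational signature with positive arities. We write A → Γ if there is a homomorphism from A to Γ. The problem CSP(Γ) asks whether a given finite A satisfies A → Γ. We identify it with its class of yes-instances.

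A finite or countable Γ is *ω-categorical* if its automorphism group has finitely many orbits on k-tuples for every k. A *polymorphism* is a homomorphism f: Γⁿ → Γ. It is *totally symmetric* if f(x₁,…,xₙ) depends only on the set {x₁,…,xₙ}. A *semilattice* polymorphism is a binary one that is associative, commutative and idempotent. It generates totally symmetric polymorphisms of all arities.

### Previous results

For finite Γ, totally symmetric polymorphisms of all arities put CSP(Γ) in P, by arc consistency [9, 11, 15]. Bodirsky and Kára proved tractability for the first-order reducts of (ℚ,<) preserved by min [4].

The best previous general result is due to Bodirsky, Macpherson and Thapper [6]. They proved tractability under the additional assumption that the number of orbits of n-element subsets grows sub-exponentially. This assumption already fails for ℚ² with its two coordinate orders. They conjectured that ω-categoricity suffices, and left this open even for semilattice polymorphisms.

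To my knowledge, not even decidability was known in this generality. Indeed, ω-categorical CSPs can be undecidable [3], and can have arbitrarily high complexity despite strong algebraic properties [12]. Without a finiteness assumption, a semilattice polymorphism does not imply decidability [6].

### New results

**Theorem 1.** *Let Γ be ω-categorical with totally symmetric polymorphisms of all arities. Then CSP(Γ) is in P. An instance with n elements and tuples in total can be solved in time n²(log n)^{O(1)}, with constants depending on Γ.*

The *incidence graph* I(A) has a vertex for each element of A and a vertex (R,ā) for each ā ∈ R^A. It has an edge labelled π_{R,i} from (R,ā) to aᵢ. The *two-way μ-calculus* is the modal μ-calculus with modalities for each edge relation and its converse.

**Theorem 2.** *For ω-categorical Γ the following are equivalent.*

1. *Γ has totally symmetric polymorphisms of all arities.*
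2. *There is a two-way μ-calculus formula ψ such that, for finite A, we have A → Γ if and only if ψ holds at every vertex of I(A).*
3. *Γ is homomorphically equivalent to a structure that is first-order interpretable in (ℚ,<) and has a semilattice polymorphism.*

The last result concerns monadic second-order logic (MSO). Janin and Walukiewicz identified its bisimulation-invariant fragment with the μ-calculus [14]. Colcombet, Doumane and Kuperberg proved the same over finite structures [8]. For *two-way* bisimulation over finite structures, Pflueger, Marti and Kostylev treated a fragment of MSO, parameter-free monadic least fixpoint logic [18]. We treat full MSO under a monotonicity assumption. The case without that assumption is not settled here.

**Theorem 3.** *Over finite Kripke structures, an MSO formula φ(x) is invariant under two-way bisimulation and preserved under adding edges if and only if it is equivalent to a two-way μ-calculus formula in negation normal form without boxes.*

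### Method

Our argument resembles the uniform-construction method of Enqvist, Seifan and Venema [10]. They replace each one-step neighbourhood by a uniformly built pre-image on which a second-order condition collapses to a modal one. Pasting these together gives a bisimilar pre-image of the whole structure. It has the second-order property exactly when a modal parity automaton accepts the original structure.

We consider the property "there is a homomorphism to Γ". The pre-images in [10] are infinite trees, which lose the relevant information: the unravelling of a directed cycle maps to (ℚ,<). So our pre-images must be finite. Section 3 gives a finite local construction, the *necklace*, which reduces satisfiability to conditions on closed walks. Section 4 checks those conditions with a modal automaton and folds an accepting run into a finite pre-image.

## 2. Coverings and admissible templates

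A *graph* is a structure with only unary and binary relations. A *direction* a is a binary symbol R or its formal converse R⁻, interpreted as the converse relation. A *step* from a vertex v of G is a pair (a,w) with (v,w) ∈ a^G.

A *covering* h: H → G is a surjective homomorphism such that, for each vertex x of H:

- x and h(x) satisfy the same unary predicates;
- each step (a,w) from h(x) lifts to a step (a,y) from x with h(y) = w.

Lifts need not be unique. Coverings are two-way bisimulations, so they preserve and reflect two-way μ-calculus formulas.

For any structure Γ, the *set structure* Γ⁺ (cf. [11]) consists of the finite nonempty subsets of Γ. A tuple (X₁,…,X_r) is in R if R^Γ ∩ (X₁×⋯×X_r) projects onto every Xᵢ.

A *pp-formula* is an existentially quantified conjunction of atomic formulas, with equality allowed. We will use the following observation.

> (∗) If a finite nonempty set of tuples satisfies a pp-formula in Γ, then the tuple of its coordinate projections satisfies that formula in Γ⁺.

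To see this, choose witnesses for each tuple, and interpret each variable by the set of values it takes.

**Definition.** A graph B is *admissible* if

- **(A1)** B has finitely many pp-definable binary relations, and
- **(A2)** every finite graph that maps to B⁺ maps to B.

Condition (A2) says that every pp-sentence true in B⁺ is true in B.

**Lemma 4.** *Condition (A2) holds if and only if, for every covering H → G of finite graphs, H → B implies G → B.*

*Proof.* If h: H → G is a covering and f: H → B is a homomorphism, then v ↦ f(h⁻¹(v)) is a homomorphism G → B⁺. Conversely, let v ↦ X_v be a homomorphism G → B⁺. The substructure of G×B on {(v,b) : b ∈ X_v} is finite, covers G, and maps to B. ∎

Throughout Sections 3 and 4, B is a fixed admissible graph.

## 3. Satisfiability is determined by closed walks

### Atoms, arrows and networks

By (A1), B has finitely many pp-definable subsets. An *atom* is a minimal nonempty one. A pp-definable set that meets an atom contains it.

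For atoms p and q, an *arrow* R: p → q is a nonempty pp-definable relation R ⊆ p×q. There are finitely many arrows. We write RS for composition (first R, then S), R\* for the converse, and 1 for the identity relation on an atom.

By minimality, an arrow projects onto both p and q. Hence composites of arrows are arrows, and

$$RR^*\supseteq 1,\qquad R^*R\supseteq 1. \tag{1}$$

An arrow R: p → p is *reflexive* if R ⊇ 1.

A *network* is a finite directed multigraph, possibly with loops. Each vertex v carries an atom λ(v), and each edge from v to w carries an arrow λ(v) → λ(w). A *solution* assigns to each v an element of λ(v) so that all edge relations hold.

A network N′ *covers* N if there is a label-preserving morphism of multigraphs h: N′ → N, surjective on vertices, with the following lifting property. Every edge leaving h(x) lifts to an edge leaving x, and every edge entering h(x) lifts to an edge entering x.

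**Lemma 5.**

(a) *If a solvable network covers N, then N is solvable.*

(b) *If R: p → p is an arrow and Rⁿ contains a pair (b,b) for some n ≥ 1, then R is reflexive.*

*Proof.* (a) Fix a solution of the covering network. Let X_v be the set of its values on the vertices above v. For an edge of N from v to w, the pairs of values on the edges above it form a set with projections X_v and X_w. By (∗), the pp-sentence expressing that N is solvable holds in B⁺. By (A2), it holds in B.

(b) The directed n-cycle with all edges labelled R is solvable, and it covers a single loop labelled R. By (a), the pp-definable set {c : (c,c) ∈ R} ⊆ p is nonempty. Hence it equals p. ∎

### The necklace construction

Fix a network D and an atom p. Let F be a finite set of prospective edges, each with a target v in D and an arrow p → λ(v). To *attach* a subset K ⊆ F is to add one new vertex with atom p, together with the edges in K leaving that vertex.

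**Lemma 6.** *Let f₁, f₂, f₃ ∈ F be distinct. Suppose that attaching all three sets F∖{fᵢ} to D gives a solvable network. Then attaching F to D gives a solvable network.*

*Proof.* For distinct i,j ∈ {1,2,3}, the *block* D_{ij} is D with F∖{fᵢ} and F∖{fⱼ} attached, at new vertices yᵢ and yⱼ. Let M_{ij} be the set of pairs of values of (yᵢ,yⱼ) in solutions of this block. It is an arrow p → p, and its converse is M_{ji}.

A *word* is a nonempty sequence i₁j₁⋯i_kj_k over {1,2,3} in which adjacent letters differ. Its *value* is the arrow

$$M_{i_1j_1}\cdots M_{i_kj_k}.$$

Let W_{ij} be the set of values of words that begin with i and end with j. These sets are finite and nonempty; for example, 1231 is a word. They satisfy

$$W_{ij}^*=W_{ji},\qquad W_{ij}W_{kl}\subseteq W_{il}\quad\text{if }j\ne k. \tag{2}$$

*Claim: W₁₂ contains a reflexive arrow.*

By (2), W₁₂ is a finite semigroup. Let E be an idempotent in its minimal ideal. By a standard fact about finite semigroups, 𝒢 = EW₁₂E is a group with identity E. Let n ≥ 2 be a multiple of its order. Choose A ∈ W₁₁ and A′ ∈ W₂₂, and put

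$$P=EAE^*\in W_{11},\qquad Q=E^*A'E\in W_{22}.$$

Each of PQ, P\*Q and P\*Q\* lies in W₁₂ and is unchanged by multiplication by E on either side. So all three lie in 𝒢. In particular (P\*Q\*)ⁿ = E, and taking converses gives (QP)ⁿ = E\*. Therefore

$$P^*=P^*E^*=P^*(QP)^n=CP,\qquad\text{where } C=(P^*Q)(PQ)^{n-1}\in\mathcal G.$$

Put S = P². Then ES = S, and CS = P\*P ⊇ 1 by (1). It follows that

$$S=ES=C^{n-1}(CS)\supseteq C^{n-1}.$$

Since (n−1)² ≡ 1 modulo n, we obtain

$$P^{2n}=S^{n-1}S\supseteq C^{(n-1)^2}S=CS\supseteq 1.$$

By Lemma 5(b), P is reflexive.

The arrow E\* is an idempotent in the minimal ideal of W₂₁. So the same argument, with the letters 1 and 2 interchanged, shows that Q is reflexive. Hence PQ ∈ W₁₂ is reflexive, which proves the claim.

Now take a word i₁j₁⋯i_kj_k with reflexive value, where i₁ = 1 and j_k = 2. Arrange disjoint copies of the corresponding k blocks in a circle. Identify the second attached vertex of each block with the first attached vertex of the next. This network, the *necklace*, is solvable because the value of the word is reflexive.

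For i ≠ j we have (F∖{fᵢ}) ∪ (F∖{fⱼ}) = F. The two letters of each block differ, so every copy of D receives a copy of every edge in F. The two letters at each junction differ too, including at the junction that closes the circle. So every junction emits a copy of every edge in F.

Thus the necklace covers D with F attached, and Lemma 5(a) applies. ∎

### The closed-walk criterion

A *walk* may traverse edges in either direction and may repeat them. Its *value* is the composite of the arrows along it, using the converse for each backward traversal. An empty walk has value 1.

**Proposition 7.** *A network is solvable if and only if all its closed walks have reflexive values.*

*Proof.* A solution supplies a pair (b,b) in the value of each closed walk. So the condition is necessary, by Lemma 5(b).

For sufficiency, we use induction on the number of vertices. The empty network is trivially solvable. Loops carry reflexive arrows and can be deleted.

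Choose a vertex y and orient all its edges away from it, taking converses where needed. Let F be this set of edges, and let D be the network with y removed. Write v_f for the target of f ∈ F and R_f for its arrow.

For all f,g ∈ F, add to D an edge from v_f to v_g labelled (R_f)\*R_g. Every closed walk in the resulting network has the value of a closed walk in the original one. By induction, the resulting network is solvable. Consequently, attaching all subsets of F of size at most two to D gives a solvable network.

For a family 𝓕 of subsets of F, let D_𝓕 be D with all members of 𝓕 attached. Choose 𝓕 maximal among the families that are closed under subsets, contain all subsets of size at most two, and have D_𝓕 solvable.

Suppose F ∉ 𝓕, and let K ⊆ F be a minimal set outside 𝓕. Then |K| ≥ 3, and every K∖{f} with f ∈ K belongs to 𝓕. Attaching these sets to D_𝓕 a second time preserves solvability, because the existing values can be copied. By Lemma 6, attaching K to D_𝓕 also preserves solvability. This contradicts maximality.

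Hence F ∈ 𝓕, and D_𝓕 contains the original network. ∎

## 4. A modal automaton

Call an arrow E: p → p *strict* if EE = E and E is not reflexive. By Lemma 5(b):

- a strict arrow contains no pair (b,b);
- the idempotent power of a non-reflexive arrow p → p is strict.

Call an infinite sequence of arrows *bad* if some suffix splits into nonempty finite blocks that all compose to the same strict arrow. A Büchi automaton recognises the bad sequences: it guesses the strict arrow and the block boundaries, and stores the composite of the current block.

Hence some deterministic parity automaton (Z,z₀,δ,Ω) accepts exactly the sequences that are not bad [13]. Here a run is accepting if the highest priority occurring infinitely often is even.

We now define a modal automaton. Its *states* are the pairs s = (p,z) of an atom p and a state z ∈ Z, with priority Ω(s) = Ω(z). The *initial states* are s_p = (p,z₀). For a direction a and atoms p,q, put

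$$a_{pq}=a^B\cap(p\times q),\qquad \mathrm{Succ}_a(p,z)=\{(q,\delta(z,a_{pq})) : a_{pq}\neq\emptyset\}.$$

The transition formula of the state (p,z) is

$$\bigwedge_{U:\ p\not\subseteq U^B}\neg U\ \wedge\ \bigwedge_a\,[a]\bigvee \mathrm{Succ}_a(p,z),$$

where U ranges over the unary predicates.

The acceptance game on a graph G has positions (v,s). A round from (v,s), with s = (p,z), proceeds as follows.

1. Eve loses if v satisfies a predicate U with p ⊈ U^B.
2. Adam chooses a step (a,w) from v.
3. Eve chooses t ∈ Succ_a(s), and play moves to (w,t).

A player who cannot move loses. Infinite plays are decided by the parity condition. Thus Eve wins an infinite play from (v,s_p) exactly when its sequence of arrows is not bad.

We use two standard facts [1, 13]. First, Eve has a positional strategy that wins from all her winning positions. Second, for each p there is a two-way μ-calculus formula ψ_p that holds at v exactly when she wins from (v,s_p). This formula is obtained by solving the transition equations, so its only modalities are boxes.

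*Example.* For B = (ℚ,<), the only atom is ℚ and the strict arrows are < and >. The automaton checks that the component of v has no infinite forward or backward path.

**Proposition 8.** *Let G be a finite graph, v a vertex, and G_v the connected component of v.*

(a) *If G → B, then Eve wins from (v,s_p) for some atom p.*

(b) *If Eve wins from (v,s_p), then there are a finite graph H, a covering H → G_v, and a homomorphism H → B that sends some vertex above v into p.*

*Proof of (a).* Choose an atom λ(u) for each vertex u in turn. Consider the values of u under those homomorphisms G → B that respect the earlier choices. They form a nonempty pp-definable set, and we take λ(u) inside it. At the end there is a homomorphism f with f(u) ∈ λ(u) for all u.

Starting from the initial state with atom λ(v), Eve always chooses the atom given by λ. The homomorphism f shows that her moves are legal. She passes the unary tests, since a predicate that meets an atom contains it.

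Suppose that the arrows of some play formed a bad sequence, with strict arrow E. Two block boundaries would occur at the same vertex u. Then (f(u),f(u)) ∈ E, which is impossible.

*Proof of (b).* Fix a positional winning strategy. Let T be the tree of finite sequences of complete rounds from (v,s_p) that follow it. Each node x has a current position, whose vertex and atom we denote by h(x) and λ(x). The node has one child for each step from h(x).

Make T a graph by giving x the unary predicates of h(x) and joining x to each child in the direction of the corresponding step. Then h: T → G_v is a covering.

Label each R-edge from x to y by the arrow R^B ∩ (λ(x)×λ(y)). Walks in T now have values. Write [x,y] for the value of the simple path from x to y.

**Step 1.** *Every walk from x to y has a value containing [x,y].*

In a tree, a walk reduces to the simple path by deleting immediate backtracks. By (1), each deletion can only shrink the value.

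**Step 2.** *If y is a descendant of x with the same current position, then [x,y] is reflexive.*

Since Eve's strategy is positional, Adam can repeat the segment from x to y forever. If [x,y] were not reflexive, its idempotent power would be strict, and Eve would lose this play.

**Step 3.** *There is a number L such that any L nodes include distinct x,y with [x,y] reflexive.*

Let Δ ≥ 1 bound the number of children of a node. Let m exceed the number of pairs consisting of a game position and an arrow. Start with a sufficiently large finite set X₁ of nodes. For i = 1,…,m, choose:

- uᵢ, the deepest common ancestor of Xᵢ;
- cᵢ, a child of uᵢ whose subtree contains the most elements of Xᵢ;
- X_{i+1}, the part of Xᵢ in that subtree;
- xᵢ, an element of Xᵢ∖X_{i+1}.

We have |X_{i+1}| ≥ (|Xᵢ|−1)/Δ. So if |X₁| is large enough in terms of m and Δ, all these sets have at least two elements. The node xᵢ exists because cᵢ is not a common ancestor of Xᵢ.

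By the pigeonhole principle, there are i < j such that uᵢ and uⱼ have the same position and [uᵢ,xᵢ] = [uⱼ,xⱼ]. Call this common arrow A. The simple path from xᵢ to xⱼ goes up to uᵢ and then down through uⱼ. By Step 2 and (1),

$$[x_i,x_j]=A^*\,[u_i,u_j]\,A\supseteq A^*A\supseteq 1.$$

**Step 4.** *For strict E, no walk in T is a concatenation of L walks of value E.*

Otherwise, let x₀,…,x_L be the successive endpoints. By Step 1 and idempotence, [xᵢ,xⱼ] ⊆ E whenever i < j. Since E contains no pair (b,b), these nodes are distinct, and no simple path between two of them has a reflexive value. This contradicts Step 3.

**Step 5.** *Folding T into a finite graph.*

We merge nodes with equal bounded ranks, an idea used by Bojańczyk to build finite models of two-way automata [7].

Take a node x, a strict arrow E: q → q, and an arrow A: q → λ(x). Let ρ_x(E,A) be the largest k ≥ 0 such that some walk ending at x consists of k walks of value E followed by one walk of value A. If there is no such k, put ρ_x(E,A) = −1. By Step 4, all these ranks lie in {−1,…,L−1}.

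If a one-edge walk from x to y has value R, then extending walks by that edge gives

$$\rho_y(E,AR)\ge\rho_x(E,A). \tag{3}$$

If E: λ(x) → λ(x) is strict, then appending an empty walk gives

$$\rho_x(E,1)\ge\rho_x(E,E)+1. \tag{4}$$

This includes the case ρ_x(E,E) = −1, because the empty walk shows that ρ_x(E,1) ≥ 0.

Identify nodes that have the same triple (h(x), λ(x), ρ_x). Let H be the resulting finite graph, whose relations are the images of those of T. The map h induces a covering H → G_v, because a step can be lifted at any representative of a class.

The atoms and arrows of T make H a network. Every edge of H is the image of an edge of T, so (3) and (4) hold in H as well.

Suppose that a closed walk at a vertex x of H has a non-reflexive value. Some repetition of it has a strict value E. Applying (3) along this repetition gives ρ_x(E,E) ≥ ρ_x(E,1), which contradicts (4).

By Proposition 7, the network H has a solution. This solution respects the unary predicates, because Eve passes all unary tests. It is therefore a homomorphism H → B, and it sends the class of the root into p. ∎

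Let ψ be the disjunction of the formulas ψ_p over all atoms p. Applying Proposition 8 and Lemma 4 to each component gives:

**Corollary 9.** *A finite graph maps to B if and only if ψ holds at all its vertices.*

### A template over the rationals

We recall progress measures [16, 17]. Let d ≥ 1 be such that all priorities are at most 2d. Index the coordinates of ℚ^d by 2d−1, 2d−3, …, 1, in that order, and order vectors lexicographically.

For a priority k, write α ▷_k β if α ≥ β after deleting the coordinates with index below k, with strict inequality when k is odd. This relation is preserved by increasing α or decreasing β.

The progress measure theorem concerns finite directed graphs with priorities. It says that the highest priority on every cycle is even if and only if there is a map m into ℚ^d with m(u) ▷_{Ω(u)} m(w) for every edge (u,w).

**Proposition 10.** *There is a graph B′, interpretable in (ℚ,<) and with a semilattice polymorphism, such that CSP(B′) = CSP(B).*

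*Proof.* The vertices of B′ are the partial functions σ from states to ℚ^d whose domain contains an initial state.

Put σ in U if every (p,z) ∈ dom σ has p ⊆ U^B. For a direction a, write σ ⇒_a τ if

$$\forall s\in\operatorname{dom}\sigma\ \ \exists t\in \mathrm{Succ}_a(s)\cap\operatorname{dom}\tau:\quad \sigma(s)\rhd_{\Omega(s)}\tau(t).$$

Put (σ,τ) in R if σ ⇒_R τ and τ ⇒_{R⁻} σ.

The domain of B′ is a finite disjoint union of powers of ℚ, and its relations are defined by order comparisons. So B′ is interpretable in (ℚ,<).

Define σ∧σ′ on dom σ ∪ dom σ′ as the pointwise lexicographic minimum, treating an undefined value as +∞. This is a semilattice operation, and it preserves the unary predicates.

It also preserves ⇒_a. Suppose σ ⇒_a τ and σ′ ⇒_a τ′, and suppose that the minimum at s is attained by σ, say. The witness t for s in σ ⇒_a τ still works, since (τ∧τ′)(t) ≤ τ(t). Thus ∧ is a polymorphism.

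Now let G be finite with G → B. Eve's positional strategy defines a directed graph on her winning positions, with one edge for each move of Adam. The highest priority on each cycle is even, so this graph has a progress measure m. Put σ_v(s) = m(v,s) whenever (v,s) is winning. By Proposition 8(a), the domain of σ_v contains an initial state. The map v ↦ σ_v is a homomorphism G → B′.

Conversely, let v ↦ σ_v be such a homomorphism. By choosing witnesses for ⇒_a, Eve can stay among the positions (v,s) with s ∈ dom σ_v. She passes all unary tests. The map (v,s) ↦ σ_v(s) is a progress measure for this strategy, so the strategy wins. Hence ψ holds everywhere, and G → B by Corollary 9. ∎

## 5. Proofs of Theorems 1 and 2

First note that A → Γ if and only if I(A) → I(Γ). For the nontrivial direction, a homomorphism of incidence graphs sends each R-tuple to an R-tuple, and its entries to the corresponding entries. Elements of A that occur in no tuple can be mapped arbitrarily.

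**Lemma 11.** *Suppose that Γ has totally symmetric polymorphisms of all arities and finitely many orbits on 2r-tuples, where r ≥ 1 bounds the arities of its relations. Then I(Γ) is admissible.*

*Proof.* The automorphisms of Γ act on I(Γ) with finitely many orbits on pairs. Every pp-definable binary relation is a union of these orbits. This gives (A1).

For (A2), let v ↦ X_v be a homomorphism from a finite graph G to I(Γ)⁺. Choose a totally symmetric polymorphism f whose arity n is at least every |X_v|. For a nonempty set X of at most n elements of Γ, let f(X) be the value of f on any listing of X with repetitions.

Map the vertices of G as follows.

- If v is the target of an edge, then X_v consists of elements of Γ. Send v to f(X_v).
- If v is the source of a π_{R,i}-edge, then X_v consists of R-tuples. Send v to the R-tuple obtained by applying f coordinatewise to a listing of X_v of length n.
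- Send isolated vertices anywhere.

The first two cases exclude each other. For a π_{R,i}-edge from u to v, the i-th projection of X_u is exactly X_v. By total symmetry, the map preserves this edge. ∎

**Proof of Theorem 1.** Apply Corollary 9 to B = I(Γ). The automaton is a fixed finite object depending only on Γ.

For an instance A of size n, the acceptance game on I(A) has O(n) positions, O(n) moves and a fixed number of priorities. With a fixed number of priorities, the algorithm of Jurdziński and Lazić computes the winning regions of a game with n positions and m moves in time mn(log n)^{O(1)} [17]. We accept if, at every vertex, Eve wins from some initial state. ∎

This proof uses ω-categoricity only through the finiteness of the number of orbits on 2r-tuples.

**Proof of Theorem 2.** We use two standard facts [2]. Structures interpretable in (ℚ,<) are ω-categorical. Also, a countable structure maps to an ω-categorical structure whenever all its finite substructures do.

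(1)⇒(2). This is Lemma 11 together with Corollary 9.

(2)⇒(1). Let A be a finite substructure of Γ⁺. Let A′ be the substructure of A×Γ on {(X,b) : b ∈ X}. It is finite and maps to Γ, so ψ holds throughout I(A′).

By the definition of Γ⁺, the first projection induces a covering I(A′) → I(A). Hence ψ holds throughout I(A), and A → Γ.

It follows that there is a homomorphism g: Γ⁺ → Γ. The operations (x₁,…,xₙ) ↦ g({x₁,…,xₙ}) are totally symmetric polymorphisms.

(1)⇒(3). Apply Proposition 10 to B = I(Γ). Define Γ′ on the domain of B′ by

$$R(\sigma_1,\dots,\sigma_k)\iff B'\models\exists\tau\ \bigwedge_{i=1}^{k}\pi_{R,i}(\tau,\sigma_i).$$

Then Γ′ is interpretable in (ℚ,<). Its relations are pp-definable in B′, so ∧ is a polymorphism of Γ′. For finite A,

$$A\to\Gamma'\iff I(A)\to B'\iff I(A)\to I(\Gamma)\iff A\to\Gamma.$$

Both Γ and Γ′ are ω-categorical, so they are homomorphically equivalent.

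(3)⇒(1). Take homomorphisms g: Γ → Γ′ and h: Γ′ → Γ, where Γ′ has a semilattice polymorphism ∧. The operations h(g(x₁)∧⋯∧g(xₙ)) are totally symmetric polymorphisms of Γ. ∎

## 6. Proof of Theorem 3

We use a theorem of Bodirsky, Knäuer and Rudolph [5]. If a nonempty MSO-definable class of finite structures is closed under disjoint unions and inverse homomorphisms, then it equals CSP(B) for some ω-categorical B. Closure under inverse homomorphisms means that G is in the class whenever G maps to a member of it.

Formulas without boxes are invariant under two-way bisimulation and preserved under adding edges. Conversely, let φ(x) have these two properties on finite structures. Call the set of propositions true at a vertex its *colour*.

We first show that φ is preserved by every colour-preserving homomorphism h: K → K′ of finite Kripke structures. Pass from K to K ⊔ K′, and extend h by the identity on K′. Then add an R-edge from x to y whenever (h(x),h(y)) is an R-edge of K′. Both operations preserve φ, and the extended map is now a covering of K′. Preservation follows from invariance.

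Next, consider graphs with the given edge relations, a predicate U_c for each colour c, and a marker predicate M. Let 𝒞 consist of the finite graphs in which:

- no vertex lies in two of the predicates U_c;
- in the Kripke structure induced on the vertices that lie in some U_c, no marked vertex satisfies φ.

The class 𝒞 is nonempty and MSO-definable. By the preceding paragraph, it is closed under inverse homomorphisms. By invariance, it is closed under disjoint unions and images of coverings. Hence 𝒞 = CSP(B) for an ω-categorical B. This B satisfies (A1), and it satisfies (A2) by Lemma 4.

View a finite Kripke structure K as such a graph, with no marked vertices. We claim that

$$K\not\models\varphi(v)\iff \psi_p\text{ holds at }v\text{ for some atom }p\subseteq M^B.$$

Suppose φ fails at v. Then K with v marked belongs to 𝒞. By Proposition 8(a), Eve wins on the marked graph from some (v,s_p). The first unary test forces p ⊆ M^B. Her strategy still wins when the mark is removed.

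Conversely, suppose Eve wins on K from (v,s_p), where p ⊆ M^B. Proposition 8(b) gives a finite covering H → K_v and a vertex x above v such that H, with x marked, maps to B. Thus φ fails at x. By invariance, it fails at v.

So φ is equivalent to the conjunction of the formulas ¬ψ_p over the atoms p ⊆ M^B. Replace each U_c by the conjunction of literals describing c, and push negations inward. All boxes become diamonds, which gives the required formula. ∎
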